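\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\SD}{S^{\mathscr{D}\mathrm{isc}}_\partial}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\BAut}{\mathrm{BAut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\li}{\mathrm{li}}
\newcommand{\interior}{\mathrm{int}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
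\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{The Disc-structure space is uncountable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Disc-structure space of any nonempty compact smooth manifold of dimension $d\ge4$ has an uncountable homotopy group: $\pi_1$ if $d$ is even and $\pi_3$ if $d$ is odd. So it is never contractible, which Krannich and Kupers had shown for spin manifolds with $d\ge5$. The classes come from the automorphism space of the $E_d$-operad, one of whose homotopy groups we show to surject onto the product of the groups $\bfZ/p$ over almost all primes. They are detected by a mod $p$ characteristic class built from cyclic configurations of $p$ points. They are realised by homology discs with cyclic symmetry, on which this class is a finite polylogarithm.
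\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
How much of a smooth manifold is remembered by its configuration spaces? Krannich and Kupers \cite{KK24} made this question precise as follows. A compact smooth $d$-manifold $M$ gives a presheaf $E_M=\Emb(-,M)$ on the $\infty$-category of finite disjoint unions of copies of $\bfR^d$, and a collar makes $E_M$ a right module over the algebra $E_{\partial M\times I}$. The \emph{Disc-structure space} $\SD(M)$ is the fibre at $E_M$ of the map from the moduli space of compact manifolds with boundary $\partial M$ to the moduli space of such modules. We base it at $M$, so there is an exact sequence
\begin{equation}\label{equ:les}
\pi_q\Diff_\partial(M)\lra\pi_q\Aut(E_M)\lra\pi_q\SD(M)\lra\pi_{q-1}\Diff_\partial(M).
\end{equation}

They prove that $\SD(M)$ depends only on the tangential $2$-type of $M$ if $d\ge5$, that it is an infinite loop space if $d\ge8$, and that it is not contractible if $d\ge5$ and $M$ is nonempty and spin. The last result rests on a dichotomy. Either the automorphism space $\Aut(E_d)$ of the little $d$-discs operad has an uncountable homotopy group, or its rational homotopy groups are computed by graph complexes, and in both cases it differs from $\mathrm{Top}(d)$. This argument does not say which case occurs, and it needs the spin structure and the bound $d\ge5$ to pass from the disc to $M$.

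Our main result removes the spin hypothesis, includes dimension $4$, and shows that a specified homotopy group is uncountable.

\begin{bigthm}\label{bigthm:manifolds}
Let $M$ be a nonempty compact smooth manifold of dimension $d\ge4$, and let $0<q\le d$ with $q\equiv 2d+1\pmod 4$. Then $\pi_q\SD(M)$ is uncountable.
\end{bigthm}

One may always take $q=1$ for even $d$ and $q=3$ for odd $d$. There is no assumption on the orientability, the fundamental group, or the boundary of $M$. The classes are supported in a disc, and they originate in the following result, which decides the dichotomy.

\begin{bigthm}\label{bigthm:operad}
For $d$ and $q$ as in Theorem~\ref{bigthm:manifolds}, there is a number $p_0$ and a surjection
\[\pi_{d+q+1}\Aut(E_d)\lra \prod_{p\ge p_0\ \mathrm{prime}}\bfZ/p.\]
\end{bigthm}

The space $\Aut(E_M)$ consists of the invertible components of the limit $T_\infty\Emb_\partial(M,M)$ of the embedding calculus tower \cite[Theorem 4.5]{KK24}, and $\Diff_\partial(M)$ has countable homotopy groups. So \eqref{equ:les} turns Theorem~\ref{bigthm:manifolds} into the following statement.

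\begin{bigcor}\label{bigcor:calculus}
For $M$ and $q$ as in Theorem~\ref{bigthm:manifolds}, the map $\Diff_\partial(M)\to T_\infty\Emb_\partial(M,M)$ has uncountable cokernel on $\pi_q$. In particular, embedding calculus does not converge for the diffeomorphism group of any nonempty compact manifold of dimension at least $4$.
\end{bigcor}

\begin{nrem}
The space $\SD(M)$ is contractible for $d\le2$ \cite{KKsurf}. The best possible statement would be that it is contractible in no other case with $M\neq\varnothing$, and we fall short of this in dimension $3$. There noncontractibility is known for some manifolds, including $D^3$ and $S^3$ \cite[Section 8.3]{KK24}, and our construction does not apply (see Remark~\ref{rem:dim3}).
\end{nrem}

\subsection{Relation to earlier work}
In dimension $4$, work of Knudsen and Kupers \cite{KnK} shows that $\SD(M)$ is disconnected if $M$ is closed, simply connected, and has more than one smooth structure. Theorem~\ref{bigthm:manifolds} needs no exotic phenomena and applies for instance to $D^4$ and $S^4$. In high dimensions, Mezher \cite{Mez} and Krannich--Kupers--Mezher \cite{KKM} studied the failure of convergence through exotic spheres and residual finiteness. See \cite{Kup} for a survey.

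We rely on the foundations and the delooping theorem of Krannich--Kupers \cite{KK26}, whose antecedent for configuration categories is due to Boavida de Brito--Weiss \cite{BW}. We also use the finite-dimensionality that follows from the computations of Fresse--Turchin--Willwacher \cite{FTW}, and the Grothendieck--Teichm\"uller action of Boavida de Brito--Horel \cite{BH1}. The idea of using the weights of this action in the embedding calculus tower is theirs \cite{BH2}.

Our characteristic class is a mod $p$ relative of Kontsevich's configuration space integrals \cite{Kon} for polygonal graphs. It was suggested by the description of the trace to topological restriction homology through periodic points \cite{MaP}. Its computation resembles Lescop's formula relating equivariant linking numbers to the Alexander polynomial \cite{Les}. According to \cite{Kup}, a relation between Disc-structure spaces and topological cyclic homology, connected to work of Naef and Safronov, is the subject of work in progress by Krannich and Mu\~noz-Ech\'aniz. We have not seen that work. We expect our classes to fit into such a relation, but we use no trace methods.

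\subsection{Summary of proofs}
Write $\Aut_k$ for the automorphism space of the $k$-truncated $E_d$-operad, and put $n=d+q+1$. There are three steps.
\begin{enumerate}[(I),leftmargin=0.9cm]
\item The time-$\epsilon$ flow of a nowhere vanishing vector field has no orbits of period $p$. This can be expressed in terms of configurations of at most $p$ points, and it leads to a secondary characteristic class $\kappa$ for families of presheaves. On families supported in a disc, $\kappa$ is given by a homomorphism $\kappa_p\colon\pi_n\Aut_p\to\bfZ/p$ that does not depend on the ambient manifold (Section~\ref{sec:class}).
\item After localisation at $p$, families of $\bfZ_{(p)}$-homology discs are as good as families of discs. We construct such homology discs with cyclic symmetry and compute $\kappa$ by equivariant localisation (Section~\ref{sec:necklaces}). It follows that $\kappa_p$ is nonzero on $\pi_n\Aut_k$ for all $k\ge p$.
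\item A weight argument shows that for large $p$ these classes can be chosen to be $p$-torsion at every finite stage. Infinite sums over the primes then make sense in the limit, which proves Theorem~\ref{bigthm:operad} (Section~\ref{sec:operad}).
\end{enumerate}
Theorem~\ref{bigthm:manifolds} follows in Section~\ref{sec:manifolds}, since by (I) the same sums are detected in every manifold.

\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
We work with $\infty$-categories. Fix $d$ and $q$ as in Theorem~\ref{bigthm:manifolds}, and write
\[q=2i-3,\qquad n=d+q+1.\]
Then $2\le i\le d-2$ and $i\equiv d\pmod 2$. The letter $p$ denotes a prime with $p>d$. Homology and cohomology have coefficients in $\bfF=\bfF_p$ unless indicated otherwise, and equivariant cohomology is Borel cohomology. We regard cochain complexes as spectra, so we can speak of homotopies between cocycles. For $C=\bfZ/p$ we write $H^*(BC)=\Lambda[\theta]\otimes\bfF[t]$ with $t=\beta\theta$, and put
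\[\xi=\theta t^{i-1}\in H^{q+2}(BC).\]
The $r$-connected cover of a based space $Y$ is $\tau_{>r}Y$.

\subsection{Truncated presheaves}
We use the framework of \cite{KK26}. The space $\Aut_\infty=\Aut(E_d)$ is the limit of the $\Aut_k$, and for $k<\infty$ the latter have finitely generated homotopy groups in positive degrees \cite[Theorem 7.22]{KK24}.

A map $\Theta\to\BAut_k$ determines an $\infty$-category $\cD_k^\Theta$ of disjoint unions of at most $k$ discs with $\Theta$-structure. For $\Theta=\ast$, $\BO(d)$, and $\BAut_k$, we call presheaves on it \emph{framed}, \emph{smooth}, and \emph{particle} presheaves. A change of $\Theta$ induces a right fibration between these categories. Left Kan extension along it is symmetric monoidal for Day convolution, and we omit it from the notation.

A compact manifold $W$ gives a $k$-truncated right module $E_W$ over $A=E_{\partial W\times I}$, and gluing corresponds to relative tensor products. We write $T_k\Diff_\partial(W)$ for the automorphism space of the smooth module, and $T_k\Diff^{\mathrm{fr}}_\partial(W)$ for that of the framed module if $W$ is framed. The category of $A$-modules is the category of presheaves on the free modules on $r\le k$ discs (cf.\ \cite[Proposition 4.8]{KK24}). We denote the values of a module $Y$ by $Y(r)$. By a \emph{cell} we mean the product of a disc $D^e$ with one of these free modules.

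\begin{lem}\label{lem:finite}
For $k<\infty$, the module $E_W$ is built from finitely many cells. In particular $T_k\Diff_\partial(W)$ has countable homotopy groups in positive degrees.
\end{lem}
\begin{proof}
This is the handle induction of \cite{Wei}. Given $k+1$ disjoint closed subsets of the interior, any $k$ points miss one of them. So $E_W$ is the colimit of the punctured cube formed by the complements of their unions. Apply this to parallel cocores of a handle of maximal positive index, and at the end to the components of a union of more than $k$ discs. By induction $E_W$ is a finite colimit of free modules on at most $k$ discs. Hence $\Map_A(E_W,E_W)$ is a finite limit of framed configuration spaces of $W$.
\end{proof}

\subsection{Powers of a presheaf}
Let $X$ be a presheaf on $\cD^\Theta_k$ and $J$ a nonempty set with $|J|\le k$. Define $X^J$ as the colimit of $X(D)$ over the category of pairs of an object $D\in\cD_k^\Theta$ and a map $J\to\pi_0D$. Restricting to nonconstant and to constant maps defines disjoint subspaces $X^J_{\ne}$ and $\Delta$ of $X^J$, and $\Delta\simeq X^1$. The space $X^1$ comes with a map to $\Theta$.

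These constructions preserve colimits in $X$. They depend only on the category of elements of $X$ with its functor $\pi_0$ to finite sets, so they are unaffected by changing $\Theta$. Discarding the discs not hit by $J$ shows that they depend only on the $|J|$-truncation. For $X=E_N$ they are the power $N^J$, the complement of its thin diagonal, and the thin diagonal. Indeed, the category of elements of $E_N$ is a localisation of the poset of open disjoint unions of discs in $N$ \cite[Proposition 2.19]{AF}. On that poset, the Seifert--van Kampen theorem \cite[A.3.1]{Lur} applies to the functor sending $j\colon J\to\pi_0D$ to $\prod_{r\in J}D_{j(r)}\subset N^J$.

\begin{lem}\label{lem:local}
For $|J|\ge2$, the complexes $C_*(X^J,X^J_{\ne})$ and $C_*(X^J,X^J_{\ne}\sqcup\Delta)$ are naturally the chains on $X^1$ with coefficients in local systems of complexes pulled back from $\BAut_k$.
\end{lem}
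\begin{proof}
Both functors preserve colimits, and on a disjoint union of discs they split as a sum over the components. So they are left Kan extended from single discs. The value on a single disc depends only on the slice category over it, on which $\Aut_k$ acts.
\end{proof}

We call the value of $(X^J,X^J_{\ne},\Delta)$ on a single disc the \emph{local model}. Over $\BO(d)$ it consists of the vector space $(\bfR^d)^J/\bfR^d$, the complement of a large ball, and the origin.

\subsection{Twisting}
Put $Z_k=BT_k\Diff_\partial^{\mathrm{fr}}(D^d)$. We use the delooping theorem in the following form, which combines Theorem 5.32 of \cite{KK26} with the smoothing theory part of Theorem A there.

\begin{thm}[Krannich--Kupers]\label{thm:delooping}
For $1\le k\le\infty$, the $k$-truncated particle module of $D^d$ has a contractible automorphism space. So the universal family over $Z_k$ is trivial as a family of particle modules, and its map to $\BAut_k$ has two nullhomotopies, one from the framing and one from this trivialisation. Their difference
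\[\phi\colon Z_k\times(D^d\times I,\partial)\lra(\BAut_k,\ast)\]
is adjoint to an equivalence $Z_k\simeq\Omega^{d+1}\tau_{>d+1}\BAut_k$, compatibly in $k$.
\end{thm}

In particular $\pi_{q+1}Z_k\cong\pi_n\Aut_k$. Given a framed disc in a manifold $N$, gluing yields a family of smooth presheaves over $Z_k$, the \emph{twisted family}. Its particle family is constant. What varies is the lift of $N\to\BAut_k$ to $\BO(d)$, which is changed over the disc by $\phi$.

\subsection{Homology discs}
In this subsection $k<\infty$, modules are framed, and $A=E_{S^{d-1}\times I}$. Let $L$ be levelwise localisation of modules with respect to $\bfZ_{(p)}$-homology. A \emph{homology disc} is a compact framed manifold $\Sigma$ that has the $\bfZ_{(p)}$-homology of a point and agrees with $D^d$ near the boundary. Put $\cM_\Sigma=\BAut(LE_\Sigma)$.

\begin{lem}\label{lem:homology-discs}\
\begin{enumerate}
\item Gluing on the complement $W$ of a framed disc in $\Sigma$ gives an equivalence $\cM_{D^d}\simeq\cM_\Sigma$.
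\item The map $Z_k\to\cM_{D^d}$ is a localisation at $p$ on universal covers.
\item There is an $e$ such that all elements of finite order in $\pi_1\cM_{D^d}$ have order dividing $p^e$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Both collars of $W$ are $\bfZ_{(p)}$-homology equivalences. They therefore induce such equivalences on all configuration spaces, by Poincar\'e duality and induction over the diagonal strata of the powers, using cohomology with compact supports. The functor $-\otimes_AE_W$ preserves colimits, so it preserves levelwise homology equivalences. Using one collar, the map of presheaves $Y\to Y\otimes_AE_W$ is a levelwise homology equivalence for free modules $Y$, hence for all $Y$. Write $\Psi Y=L(Y\otimes_AE_W)$. For local $Y$ we claim that
\[\Map_A(X,Y)\lra\Map_A(X\otimes_AE_W,\Psi Y)\]
is an equivalence for all $X$. We may assume that $X$ is free on $r$ discs. Using the other collar, $X\to X\otimes_AE_W$ is then a levelwise homology equivalence of modules, so the map in question is the equivalence $Y(r)\to(\Psi Y)(r)$. Thus $\Psi$ is fully faithful on local modules, and it sends $LE_{D^d}$ to $LE_\Sigma$.

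(ii) Put $Y=LE_{D^d}$. The values of $E_{D^d}$ are configuration spaces of $\bfR^d$, so they are simply connected and of finite type. By induction over the cells of Lemma~\ref{lem:finite} and \cite[6.2.5]{MP}, each component of $\Map_A(E_{D^d},E_{D^d})$ is nilpotent, and its map to the corresponding component of $\Map_A(E_{D^d},Y)\simeq\Map_A(Y,Y)$ is a localisation.

(iii) Let $X_0\subset X_1\subset\cdots$ be the finite filtration of $E_{D^d}$ by cells. Let $\Gamma_s\subset\pi_0\Aut(Y)$ be the stabiliser of the homotopy class of $X_s\to Y$. The first of these groups is everything and the last is trivial. Suppose the $s$th cell has dimension $a$ and is free on $r$ discs. The components of $\Map_A(X_s,Y)$ that restrict to the given one of $\Map_A(X_{s-1},Y)$ form a torsor under the cokernel $K_s$ of a homomorphism $\pi_1\Map_A(X_{s-1},Y)\to\pi_aY(r)$. The source is a $p$-local nilpotent group, so $K_s$ is a finitely generated $\bfZ_{(p)}$-module.

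The group $\Gamma_{s-1}$ acts affinely on this torsor. It acts trivially on $\pi_aY(r)$, because automorphisms fix the map $A\to Y$ and the configurations in a small disc in the collar already carry all of $\pi_aY(r)$. So it acts by translations, and $\Gamma_{s-1}/\Gamma_s$ embeds into $K_s$. This implies the claim.
\end{proof}

\section{A cyclic characteristic class}\label{sec:class}
In this section $k\ge p$. The constructions apply to families of presheaves over a space $B$ by taking powers fibrewise and cochains of total spaces.

\subsection{Cyclic powers of the Thom cocycle}
Let $w$ be the local system on $X^1$ given by $H_{d-1}(E_d(2))$. We also write $w$ for its pullback to $X^2$ along the first projection, and for the tensor product of its $p$ pullbacks to $X^p=X^{\bfZ/p}$. By Lemma~\ref{lem:local} there is a Thom cocycle in $C^d(X^2,X^2_{\ne};w)$, unique up to contractible choice. A \emph{refinement} of it is a lift
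\[u\in C^d(X^2,X^2_{\ne}\sqcup\Delta;w).\]
The $C$-equivariant map $\gamma\colon X^p\to(X^2)^p$ with components $(y_r,y_{r+1})$ sends each point of $X^p_{\ne}\sqcup\Delta$ to a tuple with some entry in $X^2_{\ne}\sqcup\Delta$. So we may form
\[P(u)=\gamma^*(u^{\times p})\in C^{pd}_C(X^p,X^p_{\ne}\sqcup\Delta;w).\]
The image of $P(u)$ in $C_C^{pd}(X^p,\Delta;w)$ is obtained by the same formula from the image of $u$ in $C^d(X^2,\Delta;w)$.

A \emph{vector field} on $X$ is a lift of $X^1\to\BAut_k$ to $\BO(d-1)$. It provides a unit vector $v$ in the local model, and hence a refinement $u_X$, namely the Thom cocycle of the affine subspace $y_0-y_1=v$. The $p$ equations $y_r-y_{r+1}=v$ have no common solution, as one sees by adding them. So in the local model $P(u_X)$ has empty support, equivariantly for $\mathrm{O}(d-1)\times C$. By Lemma~\ref{lem:local} this gives a natural nullhomotopy $h_X$ of $P(u_X)$.

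Suppose $X=E_N$ for a closed manifold $N$ with a nowhere vanishing vector field, and let $\varphi$ be its flow for a small time. Linearising near the diagonals identifies $u_X$ with the Thom cocycle of the graph $\Gamma=\{y_0=\varphi(y_1)\}$. It identifies $h_X$ with the nullhomotopy resulting from $\gamma^{-1}(\Gamma^p)=\varnothing$.

\subsection{Marked families}
Let $N\to B$ be a bundle of closed connected $d$-manifolds with a nowhere vanishing vertical vector field. Let $X$ be a family of presheaves over $B$ with a vector field.

\begin{dfn}\label{dfn:marking}
A \emph{marking} of $X$ by $N$ consists of
\begin{enumerate}
\item a map $f\colon X^1\to N$ over $B$, compatible with $w$, such that for $r\le p$ the induced map $X^r\to N^r$ is a fibrewise homology equivalence with coefficients in any tensor product of pullbacks of $w$, and
\item a homotopy from $u_X$ to $f^*u_N$ in $C^d(X^2,\Delta;w)$.
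\end{enumerate}
\end{dfn}

A marking identifies $P(u_X)$ with $f^*P(u_N)$ in $C^{pd}_C(X^p,\Delta;w)$. The difference of the nullhomotopies $h_X$ and $f^*h_N$ is thus a class
\[\delta\in H_C^{pd-1}(X^p,\Delta;w)\cong H_c^{pd-1}\big((N^p\setminus\Delta)/C;w\big),\]
where supports are fibrewise compact. The fibres of $(N^p\setminus\Delta)/C$ are $pd$-manifolds with orientation system $w$, and they map to $BC$ since $C$ acts freely. Integrating along them, we define
\[\kappa(X,N)=\int\xi\cdot\delta\ \in H^{q+1}(B).\]
This class is natural in $B$. It takes the same value on two marked families related by a map that respects vector fields and markings. If $X$ is marked by $N'$, and $N'$ is marked by $N$ through a map of degree one, then
\begin{equation}\label{equ:additive}
\kappa(X,N)=\kappa(X,N')+\kappa(N',N).
\end{equation}

There is a manifold for which part (ii) of a marking is no extra datum. Let $N_0$ be the mapping torus of the reflection of $S^{d-1}\subset\bfR^{d-1}\oplus\bfR$ in the last coordinate. It has an action of $\SO(d-1)$ and an invariant vector field $v$ in the mapping torus direction.

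\begin{lem}\label{lem:klein}
Let $B$ be connected, let $N$ have fibre $N_0$, and let $f$ be as in Definition~\ref{dfn:marking}~(i). If over some point of $B$ the classes of $u_X$ and $f^*u_N$ agree in $H^d(X^2;w)$, then the space of homotopies as in (ii) is contractible.
\end{lem}
\begin{proof}
The groups $H^*(N_0)$ are $\bfF$ in degrees $0,1$, the groups $H^*(N_0;w)$ are $\bfF$ in degrees $d-1,d$, and all others vanish. So $H^j(N_0^2;w)\to H^j(\Delta;w)$ is an isomorphism for $j\le d-1$. Hence $H^j(N_0^2,\Delta;w)$ vanishes for $j<d$ and injects into $H^d(N_0^2;w)$ for $j=d$. Fibrewise, the space of $d$-cocycles is therefore discrete, and our two cocycles are the same point of it.
\end{proof}

The hypothesis holds if over some point $f$ is a degree one map of closed manifolds, since both classes are then Poincar\'e dual to the diagonal.

\subsection{The local class}
Consider the family of local models over $\tau_{>d}\BAut_k$. The base is $d$-connected, so the Thom cocycle has a refinement $u$, unique up to homotopy. The relative cohomology $H^*_C(X^p,X^p_{\ne}\sqcup\Delta)$ of this family is, up to a shift by one, the cohomology of a fibration whose fibre is the lens space $S((\bfR^d)^p/\bfR^d)/C$ of dimension $(p-1)d-1$. Integrating along the fibre gives
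\[\kappa^\loc=\int\xi\cdot P(u)\ \in H^{n+1}(\tau_{>d}\BAut_k).\]
Evaluation on spheres yields homomorphisms, compatible in $k\ge p$,
\[\kappa_p\colon\pi_n\Aut_k\lra\bfF.\]

\begin{prop}\label{prop:twisting}
Let $N$ be a closed connected manifold with a nowhere vanishing vector field $v$ and a framed disc whose first frame vector is $v$. The twisted family $X$ over $Z_k$ has a canonical marking by the constant family $N$, which is pulled back from one over $Z_2$, and
\[\kappa(X,N)=\pm\int_{D^d\times I}\phi^*\kappa^\loc\ \in H^{q+1}(Z_k).\]
\end{prop}
\begin{proof}
As the particle family is constant, the spaces $X^J$, $X^J_{\ne}$, $\Delta$ and the Thom cocycle are those of $N$. The vector field $v$ gives one on $X$, and the two resulting lifts to $\BO(d-1)$ agree outside the disc and differ over it by $\phi$. Since $\phi$ lifts to $\tau_{>d}\BAut_k$, pulling back the refinement $u$ of the local model gives a homotopy from $u_X$ to $u_N$ that is constant outside the disc. Such a homotopy is unique up to contractible choice, because $\Omega^{d+1}K(\bfF,d-1)\simeq\ast$. This is the marking, and it involves only $2$-truncations.

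Both $h_X$ and $h_N$ are nullhomotopies in $C^{pd}_C(N^p,N^p_{\ne}\sqcup\Delta;w)$. By Lemma~\ref{lem:local} this is a complex of cochains on $Z_k\times N$ with coefficients in the cochains of the local model. There the two nullhomotopies agree outside the disc. Over the disc, their difference is the class of $\phi^*P(u)$ relative to $\partial(D^d\times I)$. The class $\delta$ is the image of this difference under the coboundary from the boundary of a tubular neighbourhood of $\Delta$. So the integral of $\xi\cdot\delta$ can be computed on that boundary, which is a bundle of lens spaces over $N$. Integrating first along the lens spaces gives the formula.
\end{proof}

\section{Necklaces}\label{sec:necklaces}
Fix a power $m\ge p$ of $p$ and an integer $2\le\lambda\le p-1$. Decompose $V=\bfR^d$ as $\bfR v\oplus\mathbf{C}\oplus\bfR^{d-3}$, and let
\[H=C_m\times\SO(d-3)\subset\SO(d-1)\]
act on it in the evident way, where $C_m$ is the group of $m$th roots of unity. We write $x\in H^2(BH;\bfZ)$ for the Euler class of the summand $\mathbf{C}$. Polar coordinates in $\mathbf{C}$ identify the complement of $\bfR v\oplus\bfR^{d-3}$ in $V$ with
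\[T=(\bfR/m\bfZ)\times\bfR^{d-1}.\]
Here $C_m$ translates the first factor, and $\bfR^{d-1}=\bfR\oplus\bfR v\oplus\bfR^{d-3}$. We will replace $T$ by a necklace $T_\lambda$ of $m$ beads. The result is a cyclic branched cover of a knot with Alexander polynomial $1-\lambda t$, but we will not need this description.

\subsection{The construction}
Consider $\bfR\times\bfR^{d-1}$ with first coordinate $z$. The group $\SO(d-3)$ acts on the last $d-3$ coordinates, and we write $\bfR^3$ for the span of the first three. Let $\Omega$ be the half-space $z\le0$ with a $1$-handle attached, the handle being an invariant tubular neighbourhood of an arc in $\bfR^3$. Choose an equivariant embedding $\iota\colon\Omega\to\interior(\Omega)$ that is the translation $z\mapsto z-1$ away from the handle, and that sends the handle to a thin tubular neighbourhood of an arc in $\bfR^3$ running $\lambda$ times over the handle. After giving the handle a full twist in $\bfR^3$ if necessary, the derivative of $\iota$ is equivariantly homotopic to the identity through a compactly supported homotopy. The only obstruction lies in $\pi_1\SO(3)$.

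A \emph{bead} is the manifold $\Omega\setminus\iota(\interior(\Omega))$. It is a bordism from $\iota(S)$ to
\[S=\partial\Omega\cong\bfR^{d-1}\sharp(S^1\times S^{d-2}),\]
and it agrees with $[-1,0]\times\bfR^{d-1}$ outside a compact set. Let $T_\lambda$ be obtained by gluing $m$ beads cyclically along $\iota$. It is an $H$-manifold that agrees with $T$ outside a compact set. We write $S_r$ for the copy of $S$ between the $(r-1)$st and the $r$th bead. Since $\bfR^{d-1}$ is convex, there is an equivariant map $f\colon T_\lambda\to T$ that is the identity outside a compact set and sends the $r$th bead to $[r,r+1]\times\bfR^{d-1}$ and $S_r$ to $\{r\}\times\bfR^{d-1}$. The beads are framed as subsets of $\bfR^d$, and the homotopy of the derivative of $\iota$ glues these framings. This gives an equivariant isomorphism
\begin{equation}\label{equ:framing}
\tau_{T_\lambda}\cong f^*\tau_T
\end{equation}
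of tangent bundles that is the identity outside a compact set.

Let $a\in H_1(S;\bfZ)$ be the class of a circle running once over the handle, and $b\in H_{d-2}(S;\bfZ)$ that of the belt sphere. Write $a_r$ and $b_r$ for their copies in $S_r$. The reduced homology of the $r$th bead is freely generated by $a_{r+1}$ and $b_r$, and in it
\begin{equation}\label{equ:relations}
a_r=\lambda a_{r+1},\qquad b_{r+1}=\lambda b_r.
\end{equation}
By Mayer--Vietoris, the integral homology of $T_\lambda$ is that of a circle together with a summand $\bfZ/(\lambda^m-1)$ in each of the degrees $1$ and $d-2$. As $\lambda^m\equiv\lambda\not\equiv1\pmod p$, the map $f$ is a $\bfZ_{(p)}$-homology equivalence.

Replacing $T\subset V$ by $T_\lambda$ and restricting to a large ball $D\subset V$, we obtain a homology disc $\Sigma$ with an $H$-action and an equivariant framing $\tau_\Sigma\cong\Sigma\times V$. Identify $D$ with an $\SO(d-1)$-invariant disc around a point of $N_0$ lying over a pole of $S^{d-1}$, so that the two meanings of $v$ agree. Put $N_1=(N_0\setminus\interior(D))\cup\Sigma$. This is an $H$-manifold with an invariant vector field and an equivariant map $f\colon N_1\to N_0$ of degree one. By Lemma~\ref{lem:klein}, the bundle over $BH$ with fibre $N_1$ is marked by that with fibre $N_0$.

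\subsection{The support of the marking}
We write $u_1$ and $u_0$ for the refined Thom cocycles of $N_1$ and $N_0$. The cocycles $u_1$ and $f^*u_0$ agree outside a compact subset of $T_\lambda\times T_\lambda$.

\begin{lem}\label{lem:support}
The isomorphism \eqref{equ:framing} can be chosen so that the marking is given by an equivariant homotopy $\widetilde u$ from $u_1$ to $f^*u_0$ that is constant outside a compact subset of $T_\lambda\times T_\lambda$.
\end{lem}
\begin{proof}
By the uniqueness in Lemma~\ref{lem:klein} it suffices to find some such homotopy. The obstruction is the class of the difference in the $H$-equivariant version of $H_c^d(T_\lambda\times T_\lambda,\Delta)$. Now $H^*_c(T_\lambda)$ is $\bfF$ in degrees $d-1$ and $d$, and zero otherwise. As $2d-2>d$, the group $H_c^j(T_\lambda\times T_\lambda,\Delta)$ vanishes for $j<d$, and for $j=d$ it is $H_c^{d-1}(\Delta)\cong\bfF$. So the equivariant obstruction vanishes as soon as the nonequivariant obstruction $o\in\bfF$ does.

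Suppose $d$ is odd. Exchanging the two factors acts trivially on $H_c^{d-1}(\Delta)$. It takes $o$ to $(-1)^do'$, where $o'$ is the obstruction for the opposite vector fields. Rotating $v$ to $-v$ in the framings of $T_\lambda$ and $T$ shows that $o'=o$. Hence $o=0$.

Suppose $d$ is even. The clutching function of the tangent bundle of $S^d$ is an $\SO(d-3)$-equivariant compactly supported map $\bfR^{d-1}\to\SO(d)$, where the action on the target is by conjugation. Its evaluation on a unit vector has degree $\pm2$. Composing \eqref{equ:framing} with the pullback of this function along $T_\lambda\to T\to\bfR^{d-1}$ changes the vector field by twice a generator of $H_c^{d-1}(T_\lambda)$, so it changes $o$ by $\pm2$. Since $p$ is odd, repeating this achieves $o=0$.
\end{proof}

We fix such a choice from now on.

\subsection{The computation}
The answer involves the finite polylogarithm (see \cite{EG})
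\[\li_i(\lambda)=\sum_{s=1}^{p-1}\frac{\lambda^s}{s^i}\ \in\bfF.\]

\begin{prop}\label{prop:computation}
There is a unit $c\in\bfF^\times$ such that
\[\kappa(N_1,N_0)=c\cdot\frac{\li_i(\lambda)}{1-\lambda}\cdot x^{i-1}\ \in H^{2i-2}(BH).\]
\end{prop}
\begin{proof}
\emph{Step 1: reduction to groups of order $p$.} In even degrees, $H^*(BH)$ injects into the polynomial ring on $x$ and the generators of the cohomology of the classifying space of a maximal torus of $\SO(d-3)$. A homogeneous polynomial of degree $i-1<p$ is determined by its values at the $\bfF$-points with $x=1$. So it suffices to prove the formula after restriction to each subgroup $G=\langle g\rangle\subset H$ of order $p$ for which $g$ rotates $\mathbf{C}$ by $2\pi/p$, with $c$ independent of $G$. Below, all signs $\pm$ are independent of $G$ and of the index $s$. Choose $\theta_G\in H^1(BG)$ with $\beta\theta_G=x$. Note that $G$ acts freely on $T_\lambda$, and that $g$ carries $S_r$, $a_r$, $b_r$ to $S_{r+m/p}$, $a_{r+m/p}$, $b_{r+m/p}$.

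\medskip

\emph{Step 2: localisation.} Regard $\widetilde u$ as a cocycle on $N_1\times N_1\times[0,1]$. Then $\gamma^*(\widetilde u^{\times p})$ is a compactly supported $G$-equivariant cocycle on the manifold
\[Q=\big((N_1^p\setminus\Delta)/C\big)\times(0,1),\]
because at both ends of the interval it vanishes for reasons of support. It represents the suspension of $\pm\delta$. By the localisation theorem for $G$ (see \cite[Chapter 3]{AP}), after inverting $x$ a compactly supported class on $Q$ is determined by its restriction to $Q^G$. Hence $\kappa$ is the sum over the components of $Q^G$ of the integrals of $\pm\xi\cdot\gamma^*(\widetilde u^{\times p})/e(\nu)$, where $e(\nu)$ is the equivariant Euler class of the normal bundle.

Let $F=N_1^G$. A $C$-orbit of tuples is fixed by $G$ if either all entries lie in $F$, or the tuples have the form $(y,g^sy,g^{2s}y,\ldots)$ with $y\notin F$ and $1\le s\le p-1$. So $Q^G$ is the disjoint union of
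\[Q_0=\big((F^p\setminus\Delta)/C\big)\times(0,1)\qquad\text{and}\qquad Q_s=\big((N_1\setminus F)/G\big)\times(0,1).\]
The set $F$ is disjoint from $T_\lambda$. By Lemma~\ref{lem:support}, near $F\times F$ the cocycle $\widetilde u$ is thus supported on $\Gamma\times[0,1]$. As $\gamma^{-1}(\Gamma^p)=\varnothing$, the contribution of $Q_0$ is zero.

\medskip

\emph{Step 3: the contribution of $Q_s$.} Let $\eta_s\in H^d_c(Q_s)$ be the pullback of $\widetilde u$ along $y\mapsto(y,g^sy)$. The equation $y=\varphi(g^sy)$ implies $y=\varphi^p(y)$ and so has no solution. Therefore $\eta_s$ does have compact support, contained in $(T_\lambda/G)\times(0,1)$.

The group $G\times C$ acts on the preimage of $Q_s$ in $N_1^p\times(0,1)$, with constant isotropy group that projects isomorphically to $C$. This identifies the Borel construction with $Q_s\times BC$. Up to translating its entries by powers of $g$, the restriction of $\gamma$ is the diagonal of the map $y\mapsto(y,g^sy)$. These translations do not affect the Borel construction, so $\gamma^*(\widetilde u^{\times p})$ restricts to Steenrod's total $p$th power of $\eta_s$. As $Q_s$ has dimension $d+1$, this is
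\[c_1\,\eta_s\,t^{(p-1)d/2}+(\text{a multiple of }\theta)\]
for a unit $c_1$ that depends only on $d$ and $p$ \cite[Chapter VII]{SE}. The second summand is annihilated by $\xi$. The normal bundle is the tensor product of the tangent bundle of $(N_1\setminus F)/G$ with the reduced regular representation of $C$. So $e(\nu)$ is $c_2t^{(p-1)d/2}$, for another such unit $c_2$, plus terms of degree at least $2$ on $Q_s$. These terms are annihilated by $\eta_s$. The integrand is thus $\pm(c_1/c_2)\,\eta_s\theta t^{i-1}$.

To integrate over $BG$ we rewrite the Borel construction as $Q_s\times BG$. Let $\theta'\in H^1(Q_s)$ classify the $G$-cover of $Q_s$. A generator of $C$ acts on this cover as $g^{\pm s}$, so $\theta=\pm s^{-1}(\theta'-\theta_G)$, and $t=\beta\theta$. Only the terms of degree one on $Q_s$ in $\theta t^{i-1}$ matter. We conclude that
\begin{equation}\label{equ:localised}
\kappa(N_1,N_0)|_{BG}=\pm\frac{c_1}{c_2}\,x^{i-1}\sum_{s=1}^{p-1}s^{-i}\int_{Q_s}\eta_s\theta'.
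\end{equation}

\emph{Step 4: linking numbers.} On $T_\lambda/G$ the class $\theta'$ is Poincar\'e dual to the image of $S_0$. So $\int\eta_s\theta'$ is, up to sign, the value of $\widetilde u$ on $\{(y,g^sy)\mid y\in S_0\}\times[0,1]$. Put $r=sm/p$. The hypersurfaces $S_0$ and $S_r$ are disjoint, as are their images under $f$. So $\widetilde u$ restricts to a compactly supported class on $S_0\times S_r\times(0,1)$.

The locally finite homology of $S$ is concentrated in degrees $1$, $d-2$, $d-1$. The diagonal of $S\times S$ is invariant under the map $\mathrm{sw}$ that exchanges the factors, so its class is $\pm(a\times b+\mathrm{sw}_*(a\times b))$. We therefore have to evaluate $\widetilde u$ on
\[\big(a_0\times b_r+\mathrm{sw}_*(a_r\times b_0)\big)\times[0,1].\]
Choose an $\bfF$-chain $R$ in $T_\lambda$ with boundary $a_0$. Since $\widetilde u$ vanishes on the boundary of $R\times b_r\times[0,1]$, its value on $a_0\times b_r\times[0,1]$ is the difference of intersection numbers $\pm(R\cdot b_r-f(R)\cdot f(b_r))$. The second term is zero, because $f(b_r)$ bounds in $\{r\}\times\bfR^{d-1}$, which misses $f(a_0)$. So the value is $\pm\lk(a_0,b_r)$. Exchanging the factors multiplies the Thom cocycle of the diagonal by $(-1)^d$, so the same argument shows that the other summand contributes $\pm(-1)^d\lk(a_r,b_0)$, with the same sign.

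By \eqref{equ:relations} there are chains $R_j$ in the $j$th bead with $\partial R_j=a_j-\lambda a_{j+1}$. The chain $\sum_{j=0}^{m-1}\lambda^jR_j$ has boundary $(1-\lambda^m)a_0$ and crosses $S_r$ in $\lambda^ra_r$. As $\lambda^p=\lambda$ in $\bfF$, it follows that
\[\lk(a_0,b_r)=\pm\frac{\lambda^r}{1-\lambda^m}=\pm\frac{\lambda^s}{1-\lambda},\qquad \lk(a_r,b_0)=\lk(a_0,b_{m-r})=\pm\frac{\lambda^{p-s}}{1-\lambda}.\]
The sum in \eqref{equ:localised} is therefore
\[\pm\sum_{s=1}^{p-1}\frac{\lambda^s+(-1)^d\lambda^{p-s}}{s^i(1-\lambda)}=\pm\big(1+(-1)^{d+i}\big)\frac{\li_i(\lambda)}{1-\lambda}.\]
Since $i\equiv d\pmod2$, this proves the claim.
\end{proof}

\section{Theorem~\ref{bigthm:operad}: automorphisms of the $E_d$-operad}\label{sec:operad}
\subsection{Realising the class}

\begin{prop}\label{prop:nonzero}
For $p>d$ and $p\le k<\infty$, the map $\kappa_p\colon\pi_n\Aut_k\to\bfF$ is surjective.
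\end{prop}
\begin{proof}
The polynomial $\li_i$ has degree $p-1$, so it does not vanish on all of $\bfF$. It vanishes at $0$, and at $1$ since $0<i<p-1$. So we can choose $2\le\lambda\le p-1$ with $\li_i(\lambda)\ne0$. The universal cover $\widetilde Z_k$ of $Z_k$ has finite type. Choose a power $m'\ge p$ of $p$ such that $m'/p$ annihilates the $p$-torsion of $H_q(\widetilde Z_k;\bfZ)$, and put $m=p^em'$ with $e$ as in Lemma~\ref{lem:homology-discs}~(iii). Let $\Sigma$ and $N_1$ be as in Section~\ref{sec:necklaces} for these $\lambda$ and $m$.

\medskip

\emph{A class on $\cM_\Sigma$.} Gluing the universal framed module over $\cM_\Sigma$ to the complement of $D$ in $N_0$ gives a family $X$ of smooth presheaves. Since $LE_\Sigma(1)=L\Sigma$ is contractible, $X^1$ is the constant family $N_0$ with its tangent bundle, so $X$ has a vector field. Over the base point there is a map $E_{N_1}\to X$. The functor sending a framed module to the chains on the $r$th power of the glued presheaf, twisted by copies of $w$, preserves colimits. It therefore inverts the levelwise homology equivalence $E_\Sigma\to LE_\Sigma$. Hence Lemma~\ref{lem:klein} provides a marking of $X$ by $N_0$, and we obtain
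\[\kappa_\Sigma=\kappa(X,N_0)\in H^{q+1}(\cM_\Sigma).\]

Choose a framed disc in $\Sigma$ and consider the map $Z_k\to\cM_{D^d}\simeq\cM_\Sigma$ from Lemma~\ref{lem:homology-discs}. The pullback of $X$ receives a map from the twisted family of $N_1$. This map respects markings, as they are unique. The class $\kappa$ of the constant family $N_1$, marked by $N_0$, vanishes since it has positive degree. So by \eqref{equ:additive} and Proposition~\ref{prop:twisting}, the pullback of $\kappa_\Sigma$ to $Z_k$ is $\pm\int\phi^*\kappa^\loc$.

\medskip

\emph{A family of homology discs.} Put $B_m=\SO(d-1)/(C_m\times\SO(d-3))$. The $H$-actions on $V$, $D$, and $N_0$ extend to $\SO(d-1)$, so the associated bundles over $B_m$ are trivialised. The bundle with fibre $\Sigma$ is thus a bundle of homology discs with fixed boundary, and it gives a map $B_m\to\cM_\Sigma$. The pullback of $X$ receives a map from the bundle with fibre $N_1$. By Proposition~\ref{prop:computation}, the pullback of $\kappa_\Sigma$ is a nonzero multiple of $x^{i-1}$.

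The group $\pi_1B_m$ is finite cyclic, and $B_{m'}\to B_m$ is its cover of degree $p^e$. By Lemma~\ref{lem:homology-discs}~(iii), the composite $B_{m'}\to\cM_\Sigma$ is trivial on $\pi_1$, so it lifts to the universal cover. By part (ii) of that lemma, the latter is the localisation of $\widetilde Z_k$ at $p$.

The space $B_{m'}$ is a circle bundle with Euler class $m'x$ over the Grassmannian of oriented $2$-planes in $\bfR^{d-1}$. This Grassmannian is a complex quadric of dimension $d-3$, and $x^{d-3}$ is twice a generator of its top cohomology. Since $i-1\le d-3$, the class $x^{i-1}$ has order $m'$ in its cohomology with $\bfZ/m'$-coefficients. By the Gysin sequence the same holds in $H^{q+1}(B_{m'};\bfZ/m')$. So $x^{i-1}$ evaluates to a unit on some class in $H_{q+1}(B_{m'};\bfZ/m')$.

\medskip

\emph{A spherical class.} We have found a class $y\in H_{q+1}(\widetilde Z_k;\bfZ/m')$ whose reduction $\bar y$ mod $p$ pairs nontrivially with $\int\phi^*\kappa^\loc$. The integral Bockstein of $\bar y$ is $m'/p$ times that of $y$, so it vanishes by the choice of $m'$. Thus $\bar y$ lifts to an integral class. As $\widetilde Z_k\simeq\Omega^{d+1}Y$ for $Y=\tau_{>d+2}\BAut_k$, it follows that $\kappa^\loc$ is nonzero on $H_{n+1}(Y;\bfZ)$.

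The space $Y$ is $(d+2)$-connected and $n+1\le 2d+2$, so $\pi_{n+1}Y\to\pi_{n+1}^sY$ is onto by Freudenthal's theorem. The stable stems have no $p$-torsion in degrees below $2p-3$, so $\pi^s_{n+1}Y\to H_{n+1}(Y;\bfZ)$ is onto after localisation at $p$. Hence $\kappa^\loc$ is nonzero on $\pi_{n+1}Y=\pi_n\Aut_k$.
\end{proof}

\begin{rem}\label{rem:dim3}
The inequality $i\le d-2$ is what excludes dimension $3$. There the parity condition and $q>0$ force $i\ge3$, and $x^{i-1}$ vanishes on $B_m$.
\end{rem}

\subsection{Weights}
Let $E_d^\wedge$ be the levelwise $p$-completion of $E_d$, and $\Aut_k^\wedge$ the automorphism space of its $k$-truncation. By work of G\"oppl--Weiss \cite{GW} (see \cite[Theorem 7.8]{KK24}), the endomorphism space of this truncation is obtained by finitely many pullbacks from spaces
\begin{equation}\label{equ:pieces}
\Map_{\Sigma_r}(X,Y),\qquad r\le k,
\end{equation}
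naturally in source and target. Here $X$ is $E_d^\wedge(r)$ or its latching object, and $Y$ is $E_d^\wedge(r)$ or its matching object. The latching object is a colimit of products of spaces of operations, and the matching object is a finite limit of spaces of operations. The same description applies to $E_d$, where the spaces $X$ are finite free $\Sigma_r$-complexes \cite[Section 7.6]{KK24}. Completion preserves the components of pullbacks of nilpotent spaces of finite type. So the induction that proves \cite[Theorem 7.10]{KK24} for localisations also gives
\[\pi_n\Aut_k^\wedge\cong\pi_n\Aut_k\otimes\bfZ_p\qquad\text{for }k<\infty.\]

By \cite[Theorem E]{BH1}, for each $\mu\in\bfZ_p^\times$ there is an automorphism $\sigma$ of $E_d^\wedge$ that has degree $\mu$ on the completed sphere $E_d^\wedge(2)$. It acts by conjugation on the tower of groups $\pi_n\Aut_k\otimes\bfZ_p$.

\begin{lem}\label{lem:weights}\
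\begin{enumerate}
\item For $k\ge p$ we have $\kappa_p\circ\sigma=\mu^{\pm1}\kappa_p$ on $\pi_n\Aut_k\otimes\bfZ_p$.
\item For $k<\infty$ there is a number $\ell(k)$, independent of $p$ and $\sigma$, such that each eigenvalue of $\sigma$ on $\pi_n\Aut_k\otimes\bfQ_p$ is of the form $\mu^\ell$ with $2\le\ell\le\ell(k)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The local models are colimits of products of spaces of operations, so those of $E_d^\wedge$ have the same mod $p$ homology as those of $E_d$. Hence the definition of $\kappa^\loc$ extends to $\tau_{>d}\BAut_k^\wedge$. Conjugation by $\sigma$ is covered by a self-equivalence of the family of local models. This multiplies the class of $u$ by $\mu^{\pm1}$, so it multiplies that of $P(u)$ by $\mu^{\pm p}=\mu^{\pm1}\in\bfF$. It fixes $\xi$. It acts trivially on the cohomology of the lens space, because this is a quotient of $H^*(BC)$.

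(ii) By the description \eqref{equ:pieces}, the vector space in question has a finite $\sigma$-invariant filtration by subquotients of the spaces
\[H^a(X;\bfZ_p)\otimes_{\bfZ_p}\pi_b(Y)\otimes\bfQ\qquad\text{with }b-a\ge n,\]
where $a$ and $b$ are bounded in terms of $k$ and $n$. The action is by $\sigma^{-1}$ on $X$ and by $\sigma$ on $Y$.

The cohomology ring of $E_d(r)$ is generated by classes pulled back from $E_d(2)$. So $\sigma$ acts on the cohomology of any product of spaces of operations in degree $j(d-1)$ by $\mu^j$, and the other degrees are zero. The spectral sequence of a colimit shows that its eigenvalues on $H^a(X;\bfZ_p)\otimes\bfQ$ are of the form $\mu^j$ with $0\le j\le a/(d-1)$.

The rational homotopy Lie algebra of $E_d(r)$ is generated by $\pi_{d-1}$, on which $\sigma$ acts by $\mu$. So $\sigma$ acts by $\mu^{j'}$ on the rational homotopy group in degree $j'(d-2)+1\le j'(d-1)$, and the other degrees are zero. Passing to a finite limit, its eigenvalues on $\pi_b(Y)\otimes\bfQ$ are of the form $\mu^{j'}$ with $j'\ge b/(d-1)$, and $j'$ is bounded in terms of $b$ and $k$.

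The eigenvalues of conjugation are therefore of the form $\mu^{j'-j}$, where $j'-j$ is bounded above and is at least $n/(d-1)>1$.
\end{proof}

\subsection{Torsion classes}
Abbreviate $A_k=\pi_n\Aut_k$ for $k<\infty$. These are finitely generated abelian groups.

\begin{prop}\label{prop:torsion}
There is a $p_0>d$ such that for each prime $p\ge p_0$ there is an element $z_p\in\lim_kA_k$ with $\kappa_p(z_p)\neq0$, whose image in each $A_k$ has $p$-power order and whose image in $A_2$ is zero.
\end{prop}
\begin{proof}
By \cite[Theorem 7.22]{KK24}, the tower $A_k\otimes\bfQ$ is the tower of $n$th homotopy groups of the truncated mapping spaces from $E_d$ to its rationalisation $E_d^{\bfQ}$. All homotopy groups of these spaces in degrees at least $2$ are finite-dimensional, so no $\lim^1$-terms occur and
\[\textstyle\lim_k(A_k\otimes\bfQ)\cong\pi_n\Map(E_d,E_d^{\bfQ}).\]
This group is finite-dimensional by \cite{FTW}; indeed $n\le2d+1$ lies in the range in which it is listed in \cite[Theorem 8.4]{KK24}. So there is a $k_0$ such that the limit injects into $A_{k_0}\otimes\bfQ$. Stable images of towers of finite-dimensional vector spaces commute with extension of scalars. Hence $\lim_k(A_k\otimes\bfQ_p)$ injects into $A_{k_0}\otimes\bfQ_p$ for every $p$.

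Choose $p_0$ larger than $d$, than $\ell(k_0)+2$, and than the order of the torsion subgroup of $A_2$. Let $p\ge p_0$. The groups $A_k\otimes\bfZ_p$ are compact, so by Proposition~\ref{prop:nonzero} there is a $y\in\lim_k(A_k\otimes\bfZ_p)$ with $\kappa_p(y)\ne0$. Choose $\sigma$ such that $\mu$ is a primitive root mod $p$, let $r$ be the rank of $A_{k_0}$, and put
\[z_p=\prod_{\ell=2}^{\ell(k_0)}(\sigma-\mu^\ell)^r\,y.\]
We have $\mu^\ell\not\equiv\mu^{\pm1}\pmod p$ for all $\ell$ that occur, so $\kappa_p(z_p)\neq0$ by Lemma~\ref{lem:weights}~(i). By Lemma~\ref{lem:weights}~(ii), the image of $z_p$ in $A_{k_0}\otimes\bfQ_p$ is zero, and hence so is its image in every $A_k\otimes\bfQ_p$. Thus each component of $z_p$ lies in the torsion subgroup of $A_k\otimes\bfZ_p$, which is the $p$-torsion subgroup of $A_k$. For $k=2$ this subgroup is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigthm:operad}]
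Each $A_k$ has $p$-torsion for only finitely many $p$. So for any integers $\epsilon_p$ the sum $\sum_{p\ge p_0}\epsilon_pz_p$ is finite in each $A_k$, and it defines an element of $\lim_kA_k$. The homomorphism $\kappa_p$ factors through $A_p$ and kills torsion prime to $p$, so its value on this sum is $\epsilon_p\kappa_p(z_p)$. The map $\pi_n\Aut(E_d)\to\lim_kA_k$ is onto by the Milnor sequence. This shows that
\begin{equation}\label{equ:surjection}
(\kappa_p)_p\colon\ker\big(\pi_n\Aut(E_d)\to\pi_n\Aut_2\big)\lra\prod_{p\ge p_0}\bfF_p
\end{equation}
is surjective. The $\kappa_p$ are defined on all of $\pi_n\Aut(E_d)$, so the theorem follows.
\end{proof}

\section{Theorem~\ref{bigthm:manifolds}: uncountability for all manifolds}\label{sec:manifolds}
It remains to see that the classes just constructed survive in any manifold.

\begin{proof}[Proof of Theorem~\ref{bigthm:manifolds}]
Attaching a $d$-handle does not change the Disc-structure space \cite[Proposition 5.11]{KK24}, so we may assume that $M$ has no closed components. Then $M$ embeds into a closed connected $d$-manifold $N$ of Euler characteristic zero. To construct one, form the double of $M$, which has even Euler characteristic. Then take connected sums away from $M$, first to join the components and then with copies of $S^1\times S^{d-1}$ or $S^2\times S^{d-2}$. Choose a nowhere vanishing vector field $v$ on $N$, and a framed disc in the interior of $M$ whose first frame vector is $v$.

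Let $\cF$ be the fibre of $\BAut(E_M)\to BT_2\Diff_\partial(M)$. Gluing on the complement of $M$ in $N$ gives a family over $\cF$ of smooth presheaves with fibre $E_N$, together with a trivialisation of its $2$-truncation. The trivialisation identifies $X^1$ with $N$ over $\BO(d)$, and it identifies the triple $(X^2,X^2_{\ne},\Delta)$ with that of $N$. It therefore provides a vector field and a marking by $N$, for every prime. Evaluating the classes $\kappa$ on spheres gives a homomorphism
\begin{equation}\label{equ:detect}
\pi_{q+1}\cF\lra\prod_{p\ge p_0}\bfF_p.
\end{equation}

Let $z$ be an element of the source of \eqref{equ:surjection}. By Theorem~\ref{thm:delooping} it is a class in $\pi_{q+1}Z_\infty$ that lifts to the fibre of $Z_\infty\to Z_2$. Gluing in the chosen disc maps this fibre to $\cF$. The resulting family of presheaves is the twisted family. Its canonical marking is pulled back from $Z_2$, so the nullhomotopy in $Z_2$ identifies it with the marking given by the trivialisation of the $2$-truncation. By Proposition~\ref{prop:twisting}, the image of this class under \eqref{equ:detect} is $(\pm\kappa_p(z))_p$. As \eqref{equ:surjection} is surjective, $\pi_{q+1}\cF$ is uncountable.

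By Lemma~\ref{lem:finite} the group $\pi_{q+1}T_2\Diff_\partial(M)$ is countable, so $\pi_q\Aut(E_M)$ is uncountable. The group $\Diff_\partial(M)$ has the homotopy type of a countable CW complex \cite{Pal}. By \eqref{equ:les}, it follows that $\pi_q\SD(M)$ is uncountable.
\end{proof}

\end{document}
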